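# Frobenius Structures and Discrepant Transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iritani showed that the quantum D-module of a toric Deligne–Mumford stack decomposes under a discrepant wall-crossing. His decomposition is a divergent series in $z$, and he related it to the Gamma class for weighted blowups of compact weak-Fano stacks. We prove that it converges $p$-adically for every prime $p$. When $p$ divides the order of no stabilizer, we find the exact radius of convergence and show that the decomposition respects the Frobenius structures given by the $p$-adic Gamma class. For almost all $p$ we compute Frobenius on the residual summand in terms of the centre and a Gauss sum. Flips are included, and neither compactness nor positivity is assumed. The same results hold for the blowup of any smooth projective variety along any smooth centre.

## 1. Introduction

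Let $X_+\dashrightarrow X_-$ be a birational map of smooth Deligne–Mumford (DM) stacks with $K_{X_+}>K_{X_-}$. The quantum cohomology of $X_-$ is expected to reappear inside that of $X_+$, compatibly with the Gamma classes. For a wall-crossing of semiprojective toric DM stacks, Iritani [I1, Theorem 1.1] constructed a decomposition of equivariant quantum D-modules
$$\tau_+^*\mathrm{QDM}(X_+)\cong\tau_-^*\mathrm{QDM}(X_-)\oplus\mathscr R, \tag{1.1}$$
where $\tau_\pm$ are the mirror maps. It exists only after completion in $z$. He proved its compatibility with the Gamma class for weighted blowups with both $X_\pm$ compact and weak Fano [I1, Theorem 1.3].

In this paper we show that, at the finite places of $\mathbb Q$, both the completion and these hypotheses can be dropped. For example, when a point of a surface is blown up, the projection in (1.1) sends the exceptional curve to Euler's series $\sum_{k\ge0}k!\,z^k\mathfrak q^{-k-1}[\mathrm{pt}]$, to leading order in the other Kähler parameters. This series diverges over $\mathbb C$ and converges $p$-adically.

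### 1.1. Quantum D-modules and Frobenius structures

The quantum D-module of $Y$ is the trivial bundle with fibre the orbifold cohomology and connection $\nabla=d+z^{-1}d\tau\star_\tau$. Fix a prime $p$ and put
$$\pi^{p-1}=-p,\qquad R_p=p^{(p-1)/p^2},\qquad \mathfrak g=\pi^{(p-1)/2}\,\Gamma_p(\tfrac12)\quad(p\ne2).$$
Here $\Gamma_p$ is Morita's Gamma function. Up to sign $\mathfrak g$ is the quadratic Gauss sum: $\mathfrak g^2=(-1)^{(p-1)/2}p$.

Let $\sigma$ raise the Kähler parameters to the $p$th power. The $p$-adic Gamma class of $Y$ determines a formal isomorphism $\Phi$ from $\sigma^*\nabla$ to $\nabla$ at $z=1/\pi$ (Section 2.2). This *$\widehat\Gamma_p$-Frobenius structure* was introduced for monotone manifolds by Bai–Pomerleano–Seidel [BPS]. Like the $\widehat\Gamma$-integral structure, it is normalized at the large radius limit of $Y$.

### 1.2. Toric wall-crossings

Let $X_+\dashrightarrow X_-$ be as in (1.1). The two large radius limits are the points $\mathfrak q=0,\infty$ of a curve $\mathcal C$ in the mirror moduli space. We write $Q$ for the co-ordinates transverse to $\mathcal C$. Let $J=\deg\mathfrak q>0$ be the discrepancy, let $Z$ be the toric stack attached to the wall (Section 5.1), and put $r=\dim X_+-\dim Z$. Let $e_0$ be the least common multiple of the orders of the stabilizers of $X_\pm$. We work to an arbitrary finite order $\ell$ in the equivariant parameters.

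We first identify $\mathscr R$.

**Theorem 1.1** (Section 5.2). *There are a number field $\Bbbk$, maps $\tau_1,\dots,\tau_J$ to the orbifold cohomology of $Z$, and a homogeneous isomorphism of connections*
$$\Psi=(\Psi_-,\Psi_1,\dots,\Psi_J)\colon\ \tau_+^*\mathrm{QDM}(X_+)\longrightarrow\tau_-^*\mathrm{QDM}(X_-)\oplus\bigoplus_{j=1}^J\tau_j^*\mathrm{QDM}(Z)$$
*over $\Bbbk[z](\!(\mathfrak q^{-1/e})\!)[\![Q]\!]$, where $e=2Je_0$. It refines the expansion of (1.1) along $\mathcal C$.*

Let $\iota$ be the inclusion of the first summand. Let $\Phi_\pm$ and $\Phi_j$ be the $\widehat\Gamma_p$-Frobenius structures of $X_\pm$ and $Z$ along $\tau_\pm$ and $\tau_j$. Fix an embedding $\Bbbk\subset\mathbb C_p$. Convergence at a point $(z,\mathfrak q)$ always means convergence for all sufficiently small $Q$. Our main result is the following.

**Theorem 1.2** (Section 5.3).

1. *For every prime $p$, the maps $\tau_\pm,\tau_j$ and the pulled-back quantum connections converge for all $\mathfrak q\neq0$. The matrices $\Psi^{\pm1}$ converge when $|z|^J/|\mathfrak q|$ is small.*
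2. *Suppose $p\nmid e_0$. Then $\Psi_-$ and $\iota$ converge for $|\pi z|^J<|\mathfrak q|$, $\Phi_+$ converges for $0<|\mathfrak q|<R_p^J$, and $\Phi_-$ converges for $\mathfrak q\ne0$. At $z=1/\pi$, on the annulus $1<|\mathfrak q|<R_p^J$, we have*
$$\Psi_-\Phi_+=\Phi_-\,\sigma(\Psi_-),\qquad \Phi_+\,\sigma(\iota)=\iota\,\Phi_-.$$
3. *Suppose $p\nmid 2Je_0$. Then $\Psi^{\pm1}$ converge for $|\pi z|^J<|\mathfrak q|$, and on the same annulus*
$$\Psi\,\Phi_+=\Big(\Phi_-\oplus\bigoplus_{j=1}^J\mathfrak g^{-r}\Phi_j\Big)\sigma(\Psi).$$
4. *Both radii are exact. In (2), if $X_-$ is compact or $\ell$ is large, then $\Psi_-$ diverges for $|\pi z|^J>|\mathfrak q|$. In (3), $\Phi_+$ diverges for $|\mathfrak q|>R_p^J$.*

### 1.3. Blowups of arbitrary varieties

Now let $X_+$ be the blowup of a smooth projective variety $X_-$ along a smooth subvariety $Z$ of codimension $r\ge2$. A formal isomorphism $\Psi$ as in Theorem 1.1, with $J=r-1$, was constructed in [I2, Theorem 5.18]. Here $\mathfrak q$ is the Novikov variable of an exceptional line. The symbol $Q$ comprises the Novikov variables of $X_-$ and the even parameters of the big quantum cohomology of $X_+$.

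**Theorem 1.3** (Section 6). *After each $\Psi_j$ is rescaled by a non-zero constant, all of Theorem 1.2 holds for this decomposition, with $e_0=1$.*

**Remark 1.4.**

1. If $p\mid e_0$, the $p$th power map on the inertia stack of one of $X_\pm$ is not invertible, and its $\widehat\Gamma_p$-Frobenius structure is not defined. So Theorem 1.2(2) covers every prime for which it makes sense. For varieties it covers all primes, including $2$.
2. No convergence of quantum cohomology is assumed in Theorem 1.3.
3. Parts (2) and (3) are the counterpart of [I1, Theorem 1.3] at the finite places. We prove nothing new about complex Stokes structures, and the equivariant parameters remain formal.

### 1.4. Related works

Discrepant toric wall-crossings were studied before [I1] by González–Woodward [GW] and Acosta–Shoemaker [AS]. Formal decompositions in which every summand is a quantum D-module are known for projective bundles [IK], blowups [I2, I3] and simple GIT wall-crossings [GYY]. Theorem 1.1 is the version for toric stacks, and its proof adapts the stationary phase method of [CG, Br, IK, I2]. Shen–Shoemaker [SS] studied the complex Gamma structure of standard flips along the extremal ray.

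The non-archimedean decompositions of [HYZZ, KKPY] use a valuation that is trivial on $\mathbb Q$, so they do not see denominators. We borrow from [HYZZ] and [I2, Section 5.8] the reconstruction of $\Psi$ by Birkhoff factorization. Seidel [Se] studied the $p$-adic convergence of formal splittings for monotone manifolds.

In [BPS], the $\widehat\Gamma_p$-Frobenius structure on small quantum cohomology is shown to be overconvergent for toric Fano manifolds and Grassmannians. Like that paper, we apply Dwork's exponential to the mirror. This technique goes back to the work of Dwork [Dw] and Sperber [Sp] on confluent hypergeometric equations; see also [Ke]. Lemma 3.1(2) is a form of Boyarsky's formula [Bo]. The argument in the appendix is an algebraic version of the stabilizing divisors of Cieliebak–Mohnke [CM].

## 2. Preliminaries

### 2.1. Quantum D-module

We use even cohomology, graded by complex degree, and put $\deg z=1$. For a smooth projective variety $Y$ let $H_Y=H^*(Y;\mathbb Q)$. For a semiprojective toric DM stack let $H_Y=H^*_{\mathrm{CR},\mathbb T}(Y;\mathbb Q)/(\chi)^\ell$, where $\chi$ denotes the equivariant parameters. Linear maps are written as matrices in homogeneous $\mathbb Q$-bases.

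Let $M_Y(\tau,z)$ be the inverse of the fundamental solution $L$ of [I1, Section 2.4]. It satisfies
$$d\circ M_Y=M_Y\circ\nabla,\qquad M_Y=1+O(z^{-1}),\qquad M_Y1=1+\tau/z+O(z^{-2}),$$
and $(M_Y(-z)\alpha,M_Y(z)\beta)=(\alpha,\beta)$ for the orbifold Poincaré pairing.

### 2.2. The $\widehat\Gamma_p$-Frobenius structure

Morita's function is locally analytic on $\mathbb Z_p$, and $\Gamma_p(0)=1$. The ratio $\Gamma_p(x+1)/\Gamma_p(x)$ is $-x$ for units $x$ and $-1$ otherwise. The reflection formula [Ro, Chapter 7] reads
$$\Gamma_p(x)\Gamma_p(1-x)=(-1)^{m+1+(p-1)f}\qquad(x=pf-m,\ f\in\mathbb Z_p,\ 0\le m<p). \tag{2.1}$$
For $f\in[0,1)\cap\mathbb Z_{(p)}$ define the Taylor series
$$\gamma_f(a)=\pi^{-\lfloor pf\rfloor}\,\Gamma_p(\langle pf\rangle-a)^{-1},$$
where $\langle\cdot\rangle$ is the fractional part. Thus $\gamma_0(a)=\Gamma_p(a)$.

Suppose that $p$ divides the order of no stabilizer of $Y$. Then $[p]\colon(y,g)\mapsto(y,g^p)$ is an automorphism of the inertia stack. On each sector let $x_i$ be the Chern roots of $TY$, with ages $f_i$. Put
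$$\mathsf F_Y(\alpha)=[p]_*\Big(\prod_i\gamma_{f_i}(\pi x_i)\cup p^{-\deg_0}\alpha\Big),$$
where $\deg_0$ is the degree without age shift.

Let $K$ be the completion of $\mathbb Q_p^{\mathrm{ur}}(\pi)$. We let $\sigma$ act on $K$ by the Frobenius automorphism fixing $\pi$. It raises each variable to the $p$th power and multiplies the logarithm of each variable by $p$.

**Definition 2.1.** The *$\widehat\Gamma_p$-Frobenius structure* along a map $\tau$ is the matrix
$$\Phi=M_Y(\tau)^{-1}\,\mathsf F_Y\,\sigma(M_Y(\tau))\big|_{z=1/\pi}.$$

For small quantum cohomology of a Fano manifold, conjugation by $\pi^{\deg}$ turns this into the structure of [BPS].

### 2.3. Decomposition data

The toric case and the blowup case have a common form. The variable $\mathfrak q$ has degree $J>0$. Each monomial $Q^d$ has an additive order $|d|\in\mathbb N$. There are finitely many monomials of each order, only $1$ has order $0$, and $\deg Q^d=O(|d|)$. Put $\partial=\mathfrak q\,\partial/\partial\mathfrak q$, and let $\delta$ be the derivation with $\delta Q^d=|d|Q^d$ and $\delta\mathfrak q=0$. A superscript $\circ$ means that $Q$ is set to $0$ in power series. Let $\Lambda=\Bbbk[z](\!(\mathfrak q^{-1/e})\!)[\![Q]\!]$.

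The index $\bullet$ runs over $+,-,1,\dots,J$ and refers to $X_+,X_-,Z,\dots,Z$. The matrices $M_\bullet=M(\tau_\bullet)$ factor as
$$M_\bullet=E_\bullet\widetilde M_\bullet,\qquad E_\pm=e^{l_\pm/z},\qquad E_j=e^{(Js_j+l_j)/z},\qquad s_j=\kappa_j\mathfrak q^{1/J}.$$
Here $l_\bullet$ is a combination of logarithms of monomials, with coefficients in $H^2$. In $l_j$ the monomials carry algebraic constants. These enter the Novikov variables through the divisor equation, and they enter $E_j$ through the $p$-adic logarithm.

The matrix $\widetilde M_\bullet=1+O(z^{-1})$ is a power series in $Q$, homogeneous of degree zero. Its restriction $\widetilde M_\bullet^\circ$ is a power series with constant term $1$, in $\mathfrak q^{1/e}$ if $\bullet=+$ and in $\mathfrak q^{-1/e}$ otherwise. Finally, $\Psi$ is a homogeneous isomorphism of connections over $\Lambda$. The objects with index $\pm$ have rational coefficients.

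Homogeneity has two consequences. The $Q$-coefficients of all connection matrices are Laurent polynomials in $\mathfrak q^{1/e}$. For $\bullet\ne+$, the matrices $(\widetilde M_\bullet^\circ)^{\pm1}$ are polynomial in $z^{-1}$ and $\mathfrak q^{-1/e}$.

Since $\mathsf F\xi=p^{-1}\xi\mathsf F$ for $\xi\in H^2$, the logarithms of the variables cancel in $\Phi_\bullet$:
$$E_\pm^{-1}\mathsf F\sigma(E_\pm)=\mathsf F,\qquad E_j^{-1}\mathsf F\sigma(E_j)=e^{\pi J(\sigma s_j-s_j)}\cdot(\text{an invertible constant matrix}). \tag{2.2}$$

For $t>0$ put $\|\sum c_{ik}z^i\mathfrak q^k\|_t=\sup|c_{ik}|\,|\pi|^{-i}t^{Jk}$. We say that $\sum f_dQ^d$ *converges near* an open interval $I$ if, for each $t\in I$, there is $C$ with $\|f_d\|_t\le C^{1+|d|}$. For a homogeneous series this means convergence for $|\mathfrak q|^{1/J}/|\pi z|\in I$ and small $Q$. If a homogeneous series has no positive powers of $z$, such a bound at $t$ implies one at every smaller $t$. If it has no negative powers, the bound extends to every larger $t$.

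## 3. Dwork's exponential and hypergeometric series

Put $\theta(u)=\exp(\pi(u^p-u))=\sum\theta_nu^n$. Both $\theta$ and $\theta^{-1}$ have radius of convergence exactly $R_p$ [Ro, Chapter 7]. For a multi-index $n$ we write $\theta_n=\prod_b\theta_{n_b}$.

### 3.1. Hypergeometric factors

Let $\mathsf D$ be a nilpotent variable of degree one. For $x\in\frac1{e_0}\mathbb Z$ put
$$\phi(\mathsf D;x)=\frac{\prod_{c\le0,\ c\in x+\mathbb Z}(\mathsf D+cz)}{\prod_{c\le x,\ c\in x+\mathbb Z}(\mathsf D+cz)},\qquad\text{so that}\qquad\phi(\mathsf D;x-1)=(\mathsf D+xz)\,\phi(\mathsf D;x). \tag{3.1}$$

**Lemma 3.1.** *Let $z=1/\pi$.*

1. *The norm of $\phi(\mathsf D;x)$ grows at most exponentially in $|x|_\infty$. If $p\nmid e_0$, it grows at most polynomially.*
2. *If $p\nmid e_0$, then*
$$\sum_{n\ge0}\theta_n\,\phi(\mathsf D;x-n)=\begin{cases}\gamma_{\langle-x'\rangle}(\pi\mathsf D)\,\phi(\mathsf D/p;x')&\text{if }x=px',\ x'\in\mathbb Z_p,\\0&\text{if }x\notin p\mathbb Z_p.\end{cases}$$

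*Proof.* (1) Apart from a possible factor $\mathsf D$, we have $\phi=\prod(cz)^{\pm1}\prod(1+\mathsf D/cz)^{\pm1}$. Here $c$ runs over $m\le|x|_\infty+1$ consecutive elements of $x+\mathbb Z$, and the $e_0c$ are distinct non-zero integers of size $O(m)$. Hence $|c|^{-1}=O(m)$, and the second product is polynomially bounded. The first is exponentially bounded by Legendre's formula. If $p\nmid e_0$, counting multiples of each power of $p$ shows that $\prod c$ has valuation $m/(p-1)+O(\log m)$. The main term is cancelled by $z^m$.

(2) Put $a=\pi\mathsf D$. By (3.1) the sum equals $G(a+x)\phi(\mathsf D;x)$, where
$$G(y)=\sum_n\theta_n\frac{n!}{\pi^n}\binom yn.$$
These Mahler coefficients decay exponentially. So $G$ is locally analytic on $\mathbb Z_p$, and its Taylor series can be computed termwise. For $k\in\mathbb N$, the number $G(k)\pi^k/k!$ is the coefficient of $u^k$ in $\theta(u)e^{\pi u}=e^{\pi u^p}$. Thus $G(k)=0$ if $p\nmid k$, and
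$$G(pk)=\frac{(pk)!}{(-p)^kk!}=\frac1{\Gamma_p(-pk)}.$$
By continuity, $G$ vanishes on units and equals $1/\Gamma_p(-y)$ on $p\mathbb Z_p$.

Replacing $x'$ by $x'-1$ multiplies both $G(a+px')\phi(\mathsf D;px')$ and $\phi(\mathsf D/p;x')$ by $(a+px')/(p\pi)$. Treating $a$ as a formal variable, we may therefore assume $x'=-f$ with $0\le f<1$. Write $pf=m+f'$ with $m=\lfloor pf\rfloor$. The numbers $f',\dots,f'+m-1$ are units, so
$$G(a-pf)\,\phi(\mathsf D;-pf)=\frac{\pi^{-m}\prod_{i=0}^{m-1}(a-f'-i)}{\Gamma_p(f'+m-a)}=\gamma_f(a).\qquad\square$$

### 3.2. Stationary phase

Let $(w_b)_{b\in B}$ be $r+1$ non-zero integers with sum $J>0$, and assume $w_b\mid e_0$. Let $\mathcal G$ be the completion of the group $\{x\in\mathbb G_m^B:\prod x_b^{w_b}=1\}$ at the identity. Fix $b_0\in B$ and put
$$f=\sum_bw_b(x_b-1),\qquad\omega=\bigwedge_{b\ne b_0}d\log x_b.$$
The identity is a critical point of $f$, with Hessian determinant $Jw_{b_0}^{-2}\prod_b w_b$. Choose co-ordinates with $f=\sum_{i=1}^r\xi_i^2$, and define the formal Gaussian integral
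$$\int_s\sum_kg_k\xi^k\,d\xi=s^{-r/2}\sum_{k\in\mathbb N^r}g_{2k}\prod_i(\tfrac12)_{k_i}\,(-z/s)^{k_i}.$$
It vanishes on the image of $d+z^{-1}s\,df$. Up to sign it does not depend on the co-ordinates.

Let $s=\kappa\mathfrak q^{1/J}$ with $\kappa^J\prod w_b^{w_b}=1$, and fix roots $\kappa^{1/2}$ and $(w_b\kappa)^{1/e_0}$. Put
$$\mathcal J(\alpha)=\int_sx^{-\alpha}\omega,\qquad\mathcal I(\alpha)=e^{Js/z}\prod_b(w_bs)^{-\alpha_b}\,\mathcal J(\alpha).$$
The series $\mathcal J$ depends only on $\alpha$ modulo multiples of $w$. Its leading term is $c_0s^{-r/2}$, where $c_0^2$ is a rational number that is a unit away from $2Je_0$.

The vector field $x_b\partial_{x_b}-(w_b/J)\sum_{b'}x_{b'}\partial_{x_{b'}}$ is tangent to $\mathcal G$. Integration by parts along it gives the first of the relations
$$\mathcal I(\alpha-e_b)=z(\alpha_b+w_b\partial)\,\mathcal I(\alpha),\qquad\mathcal I(\alpha-w)=\mathfrak q\,\mathcal I(\alpha), \tag{3.2}$$
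where $e_b$ is the $b$th unit vector. The second relation is clear. The logarithm of a Gaussian integral is a sum over connected Feynman graphs, in which a graph with $k$ loops has weight $z^{k-1}$. Hence, for rational $\lambda$,
$$\mathcal J(v/z-\lambda)=c_0s^{-r/2}\,e^{h(v)/z}\,P_\lambda(v,z). \tag{3.3}$$
Here $h\in s^{-1}\mathbb Q[v][\![s^{-1}]\!]$ is independent of $\lambda$, and $P_\lambda\in1+s^{-1}\mathbb Q[v,z][\![s^{-1}]\!]$.

**Lemma 3.2.** *Let $z=1/\pi$, and let $\alpha$ be the sum of an element of $\frac1{e_0}\mathbb Z^B$ and a nilpotent vector.*

1. *The series $\mathcal J(\alpha)$ converges for large $|s|$. If $p\nmid2Je_0$, it converges for $|s|>1$.*
2. *If $p\nmid2Je_0$ and $1<|s|<R_p$, then*
$$\sum_{n\in\mathbb N^B}\theta_n\,\mathcal I(p\alpha-n)=\mathfrak g^{-r}\,\sigma\mathcal I(\alpha).$$
*Here $\sigma$ fixes $\alpha$, and both sides are to be divided by $e^{\pi Js}\prod(w_bs)^{-p\alpha_b}$.*

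*Proof.* (1) The Morse co-ordinates can be chosen to converge on a small polydisc, which gives the first assertion. Suppose $p\nmid2Je_0$. Then $f$ has $p$-integral coefficients and its Hessian is invertible modulo $p$. Completing squares gives Morse co-ordinates over $\mathcal O=W(\overline{\mathbb F}_p)$. The form $x^{-\alpha}\omega$ is analytic on the open unit polydisc. By Lemma 3.1(1), the numbers $(\frac12)_k(-\pi)^{-k}=\phi(0;-\frac12-k)$ are polynomially bounded. So for $|s|>1$, the functional $\int_s$ is continuous on analytic forms on that polydisc.

(2) Write $s'=\sigma s=\varepsilon s^p$ and $\xi'=\sigma\xi$. The constants $\varepsilon^{1/2}=\sigma(s^{1/2})/s^{p/2}$ and $c_b=(w_bs)^p/\sigma(w_bs)$ lie in $1+p\mathcal O$, and $\prod c_b^{w_b}=1$. Consider the two lifts of Frobenius on the polydisc given by
$$\psi_1^*x_b=c_bx_b^p,\qquad\psi_0^*\xi_i'=\varepsilon^{-1/2}\xi_i^p.$$
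Let $\psi_t$, $|t|\le1$, be their linear interpolation in the co-ordinates $\xi'$. Put
$$\mathcal E_t=\exp\big(\pi(s'\psi_t^*f-sf)\big)=\prod_i\theta(s\xi_i^2)\cdot\exp\big(\pi ps^pk_t(\xi)\big),\qquad k_t\in\mathcal O[t][\![\xi]\!].$$
This converges because $|s|<R_p<p^{1/p}$.

Let $\beta$ be an analytic top form. By Cartan's formula, $\frac{d}{dt}(\mathcal E_t\psi_t^*\beta)$ lies in the image of $d+\pi s\,df$. So $\int_s\mathcal E_t\psi_t^*\beta$ is a convergent power series on $|t|\le1$ with zero derivative, and is therefore constant. We claim that its value is $(p/\mathfrak g)^r\int_{s'}\beta$, where the last integral uses the co-ordinates $\xi'$.

We check this at $t=0$. By continuity we may take $\beta$ to be a monomial. The variables then separate, so we may take $r=1$. Odd monomials give zero on both sides. For $\beta=\xi'^{2k}d\xi'$, Lemma 3.1(2), applied with denominator $2$, gives
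$$\int_s\theta(s\xi^2)\,\psi_0^*\beta=p\,s'^{-k-1/2}\sum_n\theta_n\,\phi\big(0;p(-\tfrac12-k)-n\big)=p\,\gamma_{1/2}(0)\int_{s'}\beta.$$
Since $\gamma_{1/2}(0)=\mathfrak g^{-1}$, the claim follows.

Now take $t=1$ and $\beta=x^{-\alpha}\omega$. We have $\psi_1^*\beta=p^rc^{-\alpha}x^{-p\alpha}\omega$ and $\prod_b\theta(w_bsx_b)=e^{\pi J(s'-s)}\mathcal E_1$. Therefore
$$\sum_n\theta_n\prod_b(w_bs)^{n_b}\,\mathcal J(p\alpha-n)=\mathfrak g^{-r}e^{\pi J(s'-s)}c^{\alpha}\,\sigma\mathcal J(\alpha).$$
This is the assertion. The fractional powers agree because $e_0$th roots in $1+p\mathcal O$ are unique. $\square$

## 4. Formal decomposition and $p$-adic lift

In this section we consider arbitrary decomposition data as in Section 2.3. We reduce Theorem 1.2 to a few statements on the curve $Q=0$.

### 4.1. Reduction to the curve

We use the following ultrametric estimate for Birkhoff factorizations. Suppose $A=UV$, where all three matrices are $1+O(Q)$, $U-1$ has only negative powers of $z$, and $V$ has only non-negative powers. Then
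$$\|A_d\|_t\le C^{|d|}\ \text{ for all }d\quad\Longrightarrow\quad\|U_d\|_t,\ \|V_d\|_t\le C^{|d|}\ \text{ for all }d. \tag{4.1}$$
This follows by induction, since $U_d$ and $V_d$ are the negative and non-negative parts of $A_d-\sum_{d'\ne0,d}U_{d'}V_{d-d'}$.

Put $C_\bullet=(\delta\tau_\bullet)\star$ and $U_\bullet=(\widetilde M_\bullet^\circ)^{-1}\widetilde M_\bullet$.

**Proposition 4.1.** *Suppose that $C_+$ converges near $(0,\infty)$ and that $\Psi^\circ$ converges on $(t_0,\infty)$ for some $t_0$. Then $U_\bullet^{\pm1}$, the maps $\tau_\bullet$ and the connections converge near $(0,\infty)$, and $\Psi^{\pm1}$ converge near $(t_0,\infty)$. Moreover,*
$$\Psi_\bullet=U_\bullet^{-1}\Psi_\bullet^\circ U_+,\qquad\Phi_\bullet=U_\bullet^{-1}\Phi_\bullet^\circ\,\sigma(U_\bullet), \tag{4.2}$$
*the latter whenever $\Phi_\bullet$ is defined.*

*Proof.* Let $\xi_\bullet$ be the nilpotent operator $(\delta l_\bullet)\cup$. We have $z\delta\widetilde M_\bullet=\widetilde M_\bullet C_\bullet-\xi_\bullet\widetilde M_\bullet$. At $Q=0$ this shows that $C_\bullet^\circ=\xi_\bullet$ and that $\xi_\bullet$ commutes with $\widetilde M_\bullet^\circ$. So $U_\bullet$ satisfies the same equation. In terms of coefficients,
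$$(z|d|+\operatorname{ad}\xi_\bullet)\,U_{\bullet,d}=\sum_{d'\ne0}U_{\bullet,d-d'}\,C_{\bullet,d'}.$$
The inverse of $zk+\operatorname{ad}\xi_+$ has norm at most $C|k|_p^{-C}$, and $|k!|_p^{-1}\le p^k$. Hence $U_+$ converges near $(0,\infty)$.

The matrix $U_\bullet\Psi_\bullet U_+^{-1}$ intertwines $\delta+\xi_+/z$ with $\delta+\xi_\bullet/z$. Its coefficient of $Q^d$ is killed by $z|d|$ plus a nilpotent operator, so it vanishes for $d\ne0$. This gives the first formula in (4.2). The second holds because the matrices (2.2) do not involve $Q$.

The function $\det\Psi^\circ$ is a non-zero solution of a first order linear equation with Laurent polynomial coefficient. It therefore has no zeros, and $(\Psi^\circ)^{-1}$ converges on $(t_0,\infty)$. Now apply (4.1), for $t>t_0$, to
$$\Psi^\circ U_+(\Psi^\circ)^{-1}=\Big(\bigoplus_{\bullet\ne+}U_\bullet\Big)\cdot\big(\Psi(\Psi^\circ)^{-1}\big).$$
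We find that all $U_\bullet$ converge near $(t_0,\infty)$. They have no positive powers of $z$, so they converge near $(0,\infty)$. So do their inverses, since $U_\bullet^\circ=1$. The maps $\tau_\bullet$ and the connection matrices are read off from the $z^{-1}$-coefficient of $M_\bullet$. The assertion about $\Psi^{\pm1}$ follows from (4.2). $\square$

### 4.2. Crossing the wall

The matrix $\widetilde M_+^\circ$ will converge for $|\mathfrak q|<1$, and $\Psi^\circ$ for $|\mathfrak q|>1$. A degree bound carries Frobenius from the first region into the second. Put $z=1/\pi$, $a_-=1$ and $a_j=\mathfrak g^{-r}$.

**Proposition 4.2.** *Fix $\bullet\ne+$. Suppose that $\widetilde M_+^\circ$ converges for $|\mathfrak q|<1$ and that $\Psi_\bullet^\circ$ converges for $|\mathfrak q|>1$. Let $v$ run through a generating set of the $K[\chi,\mathfrak q^{1/e}]$-module $H_{X_+}\otimes K[\mathfrak q^{1/e}]$. Suppose that for each $v$ there are elements $v_0,v_1,\dots$ of this module such that:*

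* *(a) $\deg_{\mathfrak q}v_n\le n/J+O(1)$;*
* *(b) $\|\widetilde M_+^\circ v_n\|_t=O(R^{-n})$ for all $t<1$ and $R<R_p$;*
* *(c) $\sum_nM_+^\circ v_n=\mathsf F\sigma(M_+^\circ v)$ and $\sum_nM_\bullet^\circ\Psi_\bullet^\circ v_n=a_\bullet\,\mathsf F\sigma(M_\bullet^\circ\Psi_\bullet^\circ v)$.*

*The identities in (c) are divided by $E_+$ and $E_\bullet$ and read coefficientwise; the second may instead be read pointwise on $1<|\mathfrak q|<R_p^J$. Then $\Phi_+^\circ$ converges for $|\mathfrak q|<R_p^J$, and $\Psi_\bullet^\circ\Phi_+^\circ=a_\bullet\Phi_\bullet^\circ\,\sigma(\Psi_\bullet^\circ)$ on that annulus.*

*Proof.* The determinant argument above shows that $(\widetilde M_+^\circ)^{-1}$ converges for $|\mathfrak q|<1$. So (b) gives $\|v_n\|_t=O(R^{-n})$ for $t<1$. By (a), for $t'>t$,
$$\|v_n\|_{t'}=O\big((t'/(tR))^n\big).$$
Letting $t\to1$ and $R\to R_p$, we see that $\sum v_n$ converges for $|\mathfrak q|<R_p^J$. By (c), its sum is $\Phi_+^\circ\sigma(v)$. On the annulus we may apply $\Psi_\bullet^\circ$ term by term, and (c) gives
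$$\Psi_\bullet^\circ\Phi_+^\circ\,\sigma(v)=a_\bullet\Phi_\bullet^\circ\,\sigma(\Psi_\bullet^\circ)\,\sigma(v).$$
The vectors $\sigma(v)$ again generate, and $\mathsf F\chi=p^{-1}\chi\mathsf F$. Both assertions follow. $\square$

### 4.3. The inclusion and the radius of Frobenius

In both of our cases the decomposition respects the pairings, by [I1, Theorem 5.16] and [I2, Theorem 5.18]. Thus
$$(\alpha,\iota(z)\beta)=(\Psi_-(-z)\alpha,\beta). \tag{4.3}$$
In the toric case we read this in the limit $\ell\to\infty$, after inverting a homogeneous polynomial in $\chi$. It expresses each Taylor coefficient of $\iota$ in $\chi$ as a finite rational combination of those of $\Psi_-(-z)$.

A superscript $\vee$ denotes the objects obtained by replacing $\pi$ by $-\pi$. For odd $p$ this is just another choice of $\pi$. For $p=2$, the proof of Lemma 3.1 applies with $G(2k)$ multiplied by $(-1)^k$. The lemma therefore holds if we also multiply $\gamma_f$ by $(-1)^f$, and we include this sign in $\gamma^\vee_f$. Our verifications of Proposition 4.2 for $\bullet=-$ use no property of $\pi$ beyond Lemma 3.1, so they apply to both signs.

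**Lemma 4.3.** *Suppose that, for all $\ell$ and both signs of $\pi$, the matrix $\Psi_-$ converges near $(1,\infty)$ and $\Psi_-\Phi_+=\Phi_-\sigma(\Psi_-)$ near $(1,R_p)$. Then $\iota$ converges near $(1,\infty)$, and $\Phi_+\sigma(\iota)=\iota\Phi_-$.*

*Proof.* Convergence follows from (4.3). By (2.1),
$$\gamma_0^\vee(-a)\gamma_0(a)=1,\qquad\gamma^\vee_{1-f}(-a)\gamma_f(a)=p^{-1}\quad(0<f<1).$$
Put $[\alpha,\beta]=p^{-\dim X_\pm}(\alpha,\beta)|_{\chi\to\chi/p}$. Then $(\mathsf F^\vee\alpha,\mathsf F\beta)=[\alpha,\beta]$, and unitarity of $M$ gives $(\Phi_\pm^\vee\alpha,\Phi_\pm\beta)=[\alpha,\beta]$. Hence
$$(\Phi_+^\vee\alpha,\Phi_+\sigma(\iota)\beta)=[\sigma(\Psi_-^\vee)\alpha,\beta]=(\Psi_-^\vee\Phi_+^\vee\alpha,\Phi_-\beta)=(\Phi_+^\vee\alpha,\iota\Phi_-\beta).$$
The pairing is non-degenerate and $\Phi_+^\vee$ is generically invertible, so the lemma follows. $\square$

**Corollary 4.4.** *The hypotheses of Proposition 4.1 imply Theorem 1.2(1). Together with those of Proposition 4.2 for $\bullet=-$ and both signs of $\pi$, they imply (2). If $p\nmid2Je_0$ and the latter hypotheses hold for all $\bullet\neq+$, then (3) and the second assertion of (4) hold.*

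*Proof.* By (2.2), $\Phi_-^\circ$ is a Laurent polynomial. For $p\nmid 2Je_0$, the matrix $\Phi_j^\circ$ is the product of an invertible matrix of Laurent polynomials and
$$e^{\pi J(\sigma s_j-s_j)}=\theta(Js_j)\,\exp\big(\pi(J\sigma s_j-J^ps_j^p)\big).$$
The last factor and its inverse converge for $|s_j|^p<p$. So $\Phi_j^\circ$ has outer radius of convergence exactly $R_p$ in $s_j$. Parts (1)–(3) now follow from Propositions 4.1 and 4.2, formula (4.2) and Lemma 4.3. If $\Phi_+^\circ$ converged on a larger disc, the identity in (3) would continue $\Phi_j^\circ$ beyond $|s_j|=R_p$, which is impossible. $\square$

## 5. Discrepant wall-crossings

### 5.1. Toric data and mirror symmetry

We use the set-up of [I1, Sections 3.1 and 5.1]. There is an exact sequence $0\to\mathbb L\to\mathbb Z^S\to\mathbf N\to0$. The stacks $X_\pm$ are the quotients of $\mathbb C^S$ by $\mathbb L\otimes\mathbb C^\times$ for adjacent chambers $\mathsf C_\pm\subset\mathbb L_{\mathbb R}^\star$. Let $w\in\mathbb L$ be the primitive normal to the wall that is positive on $\mathsf C_+$. Put
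$$J=\sum_bw_b>0,\qquad B_\pm=\{b:\pm w_b>0\},\qquad B=B_+\cup B_-,\qquad S_0=S\setminus B.$$
Choose an integral point $\omega_0$ in the relative interior of the common face, and an integral point $\omega_+$ in the interior of $\mathsf C_+$ with $\omega_+\cdot w=1$. The stack $Z$ is the quotient of $\mathbb C^{S_0}$ by $(\mathbb L/\mathbb Zw)\otimes\mathbb C^\times$ with stability $\omega_0$. Thus $r=|B|-1$.

Torus-fixed points correspond to minimal anticones. Those of $X_\pm$ that do not belong to $X_\mp$ are the sets $I\cup\{b\}$, with $I$ a minimal anticone of $Z$ and $b\in B_\pm$. The order of the stabilizer at such a point is $|w_b|$ times the order at $I$. Hence the $w_b$ and the orders of the stabilizers of $Z$ divide $e_0$. By localization, the rank of orbifold cohomology is the sum of the orders at the fixed points. So
$$\dim H_{X_+}=\dim H_{X_-}+J\dim H_Z. \tag{5.1}$$

Introduce variables $y_b$ for $b\in S$, and put $\partial_b=y_b\,\partial/\partial y_b$ and $q^d=y^d$ for $d\in\mathbb L_{\mathbb Q}$. Using these redundant co-ordinates avoids the choice of splitting made in [I1]. Write
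$$\mathfrak q=q^w,\qquad q^d=\mathfrak q^{\omega_+\cdot d}Q^{\bar d},\qquad|\bar d|=e_0\,\omega_0\cdot d.$$
Here $\bar d\in\frac1{e_0}(\mathbb L/\mathbb Zw)$ ranges over the dual cone of the common face. We lift $\partial$ and $\delta$ to constant combinations of the $\partial_b$.

A *monomial* is a symbol $\Omega=q^du^\nu$ with $d\in\frac1{e_0}\mathbb L$ and $\nu\in\mathbb Z^S$, whose exponent $\lambda=d+\nu$ has non-negative entries. We identify $q^d$ with $u^d$ for $d\in\mathbb L$, and put $\deg\Omega=\sum\lambda_b$.

Let $Y$ be the quotient for a chamber $\mathsf C$, with equivariant toric divisor classes $\mathsf D_b$. Identify $\mathbb L_{\mathbb Q}/\mathbb L$ with the torsion of $\mathbb L\otimes\mathbb C^\times$. Let $\mathbb K_Y$ be the set of $d\in\mathbb L_{\mathbb Q}$ for which $\{b:d_b\in\mathbb Z\}$ is an anticone. Define $I_Y(q^du^\nu)=q^dI_Y(u^\nu)$, where
$$I_Y(u^\nu)=\sum_{d\in\mathbb K_Y}y^{\mathsf D/z+d}\prod_{b\in S}\phi(\mathsf D_b;d_b-\nu_b)\,\mathbf 1_{[-d]}.$$
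For $\chi\in\operatorname{Hom}(\mathbf N,\mathbb Z)$ we have
$$I_Y(u_b\Omega)=z(\partial_b-\lambda_b)I_Y(\Omega),\qquad\sum_b\chi(b)\,z\partial_bI_Y(\Omega)=\chi I_Y(\Omega). \tag{5.2}$$

Let $\mathsf C^\vee\subset\frac1{e_0}\mathbb L$ be the dual monoid. The Brieskorn module $\mathrm{Bri}_Y$ is the $\mathbb Q[z][\mathsf C^\vee]$-span of the monomials. It is a free module, and $\chi$ acts on it by $\chi\cdot\Omega=\sum_b\chi(b)(u_b+z\lambda_b)\Omega$.

**Theorem 5.1** ([CCIT, Definition 4.17, Theorems 4.26 and 4.28]; see [I1, Section 4.2]). *There is a mirror map $\tau_Y=\sum\mathsf D_b\log y_b+O(q)$ such that $\Theta_Y=M_Y(\tau_Y)^{-1}I_Y$ induces a graded isomorphism from the completion of $\mathrm{Bri}_Y$ onto $H^*_{\mathrm{CR},\mathbb T}(Y)[z][\![\mathsf C^\vee]\!]$. Finitely many monomials $\Omega_i$ form a basis of the completion over $\mathbb Q[\chi,z][\![\mathsf C^\vee]\!]$.*

The coefficients are rational by uniqueness of Birkhoff factorization. For $Z$, two elements $b,b'\in S_0$ may define the same vector, in which case one of them, say $b'$, is a ghost ray. The theorem still applies. Indeed, by the binomial theorem, adjoining $b'$ replaces $y_b$ by $y_b+y_{b'}$ in $y^{-\nu}I(u^\nu)$.

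We abbreviate the subscripts $X_\pm$ to $\pm$.

### 5.2. The residual summand

Choose classes $\mathsf D_b\in H^2_{\mathbb T}(Z)$ for $b\in B$ so that $\sum_{b\in S}\chi(b)\mathsf D_b=\chi$ for all $\chi$. This is possible because the relation already holds for those $\chi$ that vanish on $B$.

Let $s_j=\kappa_j\mathfrak q^{1/J}$ be the $J$ choices of $s$ in Section 3.2, with corresponding series $\mathcal I_j$. Let $\Bbbk$ be generated by $c_0$ and the roots chosen there. It is unramified outside $2Je_0$. Lift each $\bar d\in\mathbb K_Z$ to the element $d$ with $\omega_+\cdot d=0$. Define $I_j(q^du^\nu)=q^dI_j(u^\nu)$, where
$$I_j(u^\nu)=\sum_{\bar d\in\mathbb K_Z}y^{\mathsf D/z+d}\ \mathcal I_j\big((\mathsf D_b/z+d_b-\nu_b)_{b\in B}\big)\prod_{b\in S_0}\phi(\mathsf D_b;d_b-\nu_b)\,\mathbf 1_{[-\bar d]}.$$
By (3.1) and (3.2), $I_j$ is well defined on monomials and satisfies (5.2).

Put $\tilde y_b=y_b/(w_bs_j)$ for $b\in B$, and $\tilde y_b=y_b$ for $b\in S_0$. Then $\tilde y^w=1$.

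**Lemma 5.2.** *There is a homogeneous map $\tau_j=Js_j+\sum\mathsf D_b\log\tilde y_b+\tau_j'$, where $\tau'_j$ is a power series in the $\tilde y^d$ and $s_j^{-1}$ without constant term, with the following property. The vectors $\Theta_j(\Omega)=M_Z(\tau_j)^{-1}I_j(\Omega)$ lie in $H_Z\otimes\Lambda$ and span it modulo $(z,Q)$.*

*Proof.* Restricting exponents to $S_0$ sends $\Omega$ to a monomial $\bar\Omega$ for $Z$. Every monomial for $Z$ arises in this way, since the $\nu_b$ with $b\in B$ can be increased freely.

Let $I_Z'$ be $I_Z$ with $y^{\mathsf D/z+d}$ replaced by $\tilde y^{\mathsf D/z+d}$, the product now running over all of $S$. By Theorem 5.1 and the string and divisor equations, $I_Z'=M_Z(\tau(0))\Theta_Z$ for a map $\tau(0)=\sum\mathsf D_b\log\tilde y_b+\cdots$. By (3.3), up to a non-zero constant and a power of $\mathfrak q$,
$$I_j(\Omega)=e^{Js_j/z}\,e^{h(z\tilde\partial)/z}\,P_\lambda(z\tilde\partial,z)\,I_Z'(\bar\Omega),\qquad\tilde\partial_b=\tilde y_b\,\partial/\partial\tilde y_b\quad(b\in B).$$
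The derivatives are taken at fixed $s_j$. Only combinations tangent to $\tilde y^w=1$ occur, because $\mathcal J$ is invariant under translation by $w$.

Since $h=O(s_j^{-1})$, the equation $\dot\tau=h(\tilde\partial\tau\star_\tau)1$ has a unique solution $\tau(t)$ starting at $\tau(0)$, polynomial in $t$ at each order. The vector
$$v(t)=M_Z(\tau(t))^{-1}e^{th(z\tilde\partial)/z}P_\lambda(z\tilde\partial,z)\,I_Z'(\bar\Omega)$$
satisfies
$$v(0)=P_\lambda(z\nabla,z)\,\Theta_Z(\bar\Omega),\qquad\dot v=z^{-1}\big(h(z\nabla)-h(\tilde\partial\tau\star_\tau)\big)v.$$
The operator on the right has no negative powers of $z$ and is $O(s_j^{-1})$. So $v(1)$ has no negative powers of $z$ and equals $\Theta_Z(\bar\Omega)+O(s_j^{-1})$. Take $\tau_j=Js_j+\tau(1)$. $\square$

*Proof of Theorem 1.1.* For $\bullet\ne+$, the map $\Theta_\bullet$ extends to a $\mathbb Q[\chi,z][\mathsf C_+^\vee]$-linear map on $\mathrm{Bri}_+$, by (5.2). Expand a monomial in the basis for $X_+$ as $\Omega=\sum c_i\Omega_i$. The $c_i$ are homogeneous and $\deg\mathfrak q>0$, so they are polynomials modulo any given order in $Q$. By freeness, the truncated identity holds in $\mathrm{Bri}_+$ to that order. Thus $\Theta_\bullet(\Omega)=\sum c_i\Theta_\bullet(\Omega_i)$, and there is a unique linear map $\Psi_\bullet$ with
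$$\Psi_\bullet\Theta_+(\Omega)=\Theta_\bullet(\Omega)\quad\text{for every monomial }\Omega. \tag{5.3}$$
It is homogeneous, and it is flat by (5.2).

Reduce modulo $(z,Q)$. Each $\Psi_\bullet$ is then surjective, by Theorem 5.1 and Lemma 5.2, and it intertwines $(\partial\tau_+)\star$ with $(\partial\tau_\bullet)\star$. For degree reasons, $(\partial\tau_-)\star$ and $(\partial\tau_j)\star-s_j$ are nilpotent. The eigenvalues $0,s_1,\dots,s_J$ are distinct, so $\Psi$ is surjective modulo $(z,Q)$. By (5.1) and homogeneity, $\Psi$ is invertible over $\Lambda$.

The projection in (1.1) is induced by the identity on functions on the mirror [I1, Sections 5.3–5.4]. It therefore satisfies (5.3), and its expansion is $\Psi_-$. The composite of the inclusion in (1.1) with $\Psi_j$ is flat. If it were non-zero, its lowest term in $z$, and then in $Q$, would intertwine operators with distinct eigenvalues $0$ and $s_j$. So it vanishes, and $\Psi$ refines (1.1). $\square$

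### 5.3. Frobenius structures

**Proposition 5.3.** *Let $z=1/\pi$, $p\nmid e_0$, and let $\Omega$ be a monomial. Coefficientwise in $q$,*
$$\sum_{m\in\mathbb N^S}\theta_m\,I_\pm(\Omega^pu^m)=\mathsf F_{X_\pm}\,\sigma I_\pm(\Omega).$$
*If also $p\nmid2J$, then coefficientwise in $Q$, on $1<|\mathfrak q|<R_p^J$,*
$$\sum_{m\in\mathbb N^S}\theta_m\,I_j(\Omega^pu^m)=\mathfrak g^{-r}\,\mathsf F_Z\,\sigma I_j(\Omega).$$

*Proof.* We may drop the factor $q^d$ of $\Omega$. Apply Lemma 3.1(2) to each factor of the term indexed by $d\in\mathbb K_{X_\pm}$. The result vanishes unless every $d_b$ lies in $p\mathbb Z_p$. Since $p\nmid e_0$, this happens exactly when $d=pd'$ with $d'\in\mathbb K_{X_\pm}$. The term then becomes
$$y^{\pi\mathsf D+pd'}\prod_b\gamma_{\langle-d_b'\rangle}(\pi\mathsf D_b)\,\phi(\mathsf D_b/p;d_b'-\nu_b)\ \mathbf 1_{[-pd']}.$$
The line bundle with class $\mathsf D_b$ has age $\langle-d_b'\rangle$ on the sector $[-d']$. By the Euler sequence, the expression above is $\mathsf F\sigma$ of the term of $I_\pm(u^\nu)$ indexed by $d'$.

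For $I_j$, the same computation for $b\in S_0$ forces $d=pd'$ and produces $\mathsf F_Z$. The sum over $(m_b)_{b\in B}$ is given by Lemma 3.2(2), with $\alpha_b=\pi\mathsf D_b/p+d_b'-\nu_b$. $\square$

*Proof of Theorem 1.2.* We check the hypotheses of Corollary 4.4. For a monomial with exponent $\lambda$, the coefficient of $q^d$ in $E_\pm^{-1}I_\pm(\Omega)$ is either zero or
$$\prod_b\phi(\mathsf D_b;d_b-\lambda_b)\cdot(\text{the unit class of a sector}). \tag{5.4}$$

Let $A$ be the matrix over $\mathbb Q[\chi]/(\chi)^\ell$ with columns $E_+^{-1}I_+(\Omega_i)$. By Lemma 3.1(1), its coefficients grow at most exponentially in $\omega_+\cdot d$. The matrix $\widetilde M_+$ is the negative Birkhoff factor of $A\,(A|_{q=0})^{-1}$. The argument for (4.1), applied in the monoid $\mathsf C_+^\vee$, gives an exponential bound for $\widetilde M_+$ and hence for $C_+$. By homogeneity, $C_+$ contains $\mathfrak q^kQ^{\bar d}$ only for $k=O(1+|\bar d|)$. So $C_+$ converges near $(0,\infty)$.

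By homogeneity again, the vectors $\Theta_+^\circ(\Omega_i)$ are polynomial and generate $H_{X_+}[z,\mathfrak q^{1/e}]$ over $\mathbb Q[\chi,z,\mathfrak q^{1/e}]$. By (5.3),
$$M_+^\circ\Theta_+^\circ(\Omega)=I_+^\circ(\Omega),\qquad M_\bullet^\circ\Psi_\bullet^\circ\Theta_+^\circ(\Omega)=I_\bullet^\circ(\Omega). \tag{5.5}$$
Each $I_j^\circ(\Omega)$ is a single term of the sum defining $I_j$. So Lemmas 3.1(1) and 3.2(1) show the following.

* For every $p$, $\Psi^\circ$ converges for large $|\mathfrak q|$.
* If $p\nmid e_0$, then $\widetilde M_+^\circ$ converges for $|\mathfrak q|<1$ and $\Psi_-^\circ$ converges for $|\mathfrak q|>1$.
* If $p\nmid2Je_0$, then every $\Psi_j^\circ$ converges for $|\mathfrak q|>1$.

For $v=\Theta_+^\circ(\Omega_i)$ put
$$v_n=\sum_{|m|=n}\theta_m\,\Theta_+^\circ(\Omega_i^pu^m).$$
Condition (a) of Proposition 4.2 holds because $\Theta_+(\Omega_i^pu^m)$ is homogeneous of degree $p\deg\Omega_i+n$ and has no negative powers of $z$. Condition (b) follows from (5.4) and the polynomial bound in Lemma 3.1(1). Condition (c) is Proposition 5.3 combined with (5.5).

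It remains to prove the first assertion of (4). By (5.5), if $\Psi_-^\circ$ converges at a point, then so does $E_-^{-1}I_-^\circ(1)$. For a positive integer $k$, the coefficient of $\mathfrak q^{-k}$ in this series has lowest cohomological term
$$\pm\prod_{b\in B_+}\mathsf D_b\cdot\frac{\prod_{b\in B_+}(kw_b-1)!\,z^{kw_b-1}}{\prod_{b\in B_-}(-kw_b)!\,z^{-kw_b}}.$$
The first factor is the class of a non-empty toric substack of $X_-$. It is non-zero if $X_-$ is compact or $\ell$ is large. At $z=1/\pi$, the fraction has absolute value at least $(2k)^{-C}$ by Legendre's formula. So the series diverges for $|\mathfrak q|<1$. $\square$

## 6. Functoriality under blowups

Let $\varphi\colon X_+\to X_-$ be the blowup of Section 1.3. Write $\imath\colon Z\to X_-$ and $\jmath\colon D\to X_+$ for the inclusions of the centre and of the exceptional divisor. Put $\zeta=-D|_D$, and let $\rho_1,\dots,\rho_r$ be the Chern roots of the normal bundle of $Z$.

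We use Section 3.2 with $w=(-1,1,\dots,1)$, so that $J=r-1$ and $s_j^{r-1}=-\mathfrak q$. The order of a monomial is its degree against an ample class of $X_-$ plus its polynomial degree in the cohomology parameters. By [I2, Theorem 5.18] and [I3, Section 2], we have decomposition data as in Section 2.3, over a field unramified outside $2J$. We suppress the common logarithms of the Novikov variables of $X_-$.

### 6.1. The decomposition along the exceptional curve

Let $\mathcal H$ be the ring of pairs $c=(\alpha,f)\in H_{X_-}\times H_Z[x]$ with $f(0)=\alpha|_Z$. Put $xc=(0,xf)$. The formula
$$\mathsf k(c)=\varphi^*\alpha-\jmath_*\frac{f(\zeta)-f(0)}{\zeta}$$
defines a ring homomorphism $\mathcal H\to H_{X_+}$, which is bijective on the pairs with $\deg f\le r-1$. Define
$$\begin{aligned}
I_+(c)&=\mathfrak q^{-D/z}\Big(\mathsf k(c)+\sum_{k>0}\mathfrak q^k\,\jmath_*\Big[f(\zeta+kz)\,\frac{\phi(-\zeta;-k)}{-\zeta}\prod_b\phi(\rho_b+\zeta;k)\Big]\Big),\\
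I_-(c)&=\alpha+\sum_{k>0}\mathfrak q^{-k}\,\imath_*\Big[f(-kz)\,\phi(0;k)\prod_b\frac{\phi(\rho_b;-k)}{\rho_b}\Big],\\
I_j(c)&=f(z\partial)\,\mathcal I_j(0,\rho_1/z,\dots,\rho_r/z).
\end{aligned}$$
The initial conditions of the decomposition ([I2, Section 5.8.1]; see also [I3, Section 3]) state that, for $\deg f\le r-1$,
$$M_+^\circ\mathsf k(c)=I_+(c),\qquad M_\bullet^\circ\Psi_\bullet^\circ\mathsf k(c)=I_\bullet(c). \tag{6.1}$$

Our $x$ is $-\lambda$ in those papers. There $I_j(1)$ is given as the expansion of a Mellin–Barnes integral. Both that expansion and our series, by (3.2), solve
$$\prod_b(\rho_b+z\partial)\,I=-\mathfrak q\,z\partial I.$$
Both are scalar multiples of a series $e^{Js_j/z}s_j^{-\sum\rho_b/z-r/2}(1+O(s_j^{-1}))$, and the equation determines such a series uniquely. So they agree after the rescaling of $\Psi_j$ allowed in Theorem 1.3.

Each $I_\bullet$ satisfies $I_\bullet(xc)=z\partial I_\bullet(c)$, and the pairs with $\deg f\le1$ generate $\mathcal H$ over $\mathbb Q[x]$. Applying $z\nabla_\partial$ repeatedly to (6.1) therefore gives a graded map $\Theta\colon\mathcal H\to H_{X_+}[z,\mathfrak q]$ with
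$$M_+^\circ\Theta(c)=I_+(c),\qquad M_\bullet^\circ\Psi_\bullet^\circ\Theta(c)=I_\bullet(c)\qquad\text{for all }c\in\mathcal H. \tag{6.2}$$

### 6.2. Proof of Theorem 1.3

By homogeneity, the curve classes contributing to the coefficient of $Q^d$ in $C_+$ have degree $O(1+|d|)$. Lemma A.1 then shows that $C_+$ converges near $(0,\infty)$. The three convergence statements listed in Section 5.3 follow from (6.1) and Lemmas 3.1(1) and 3.2(1). The coefficient of $[Z]\,\mathfrak q^{-k}$ in $I_-(1)$ is $\pm((k-1)!\,z^{k-1})^r/(k!\,z^k)$. This gives the first assertion of (4) as before.

It remains to construct the $v_n$ of Proposition 4.2 for $v=\mathsf k(c)$, where $c=(\alpha,f)$ and $\deg f\le r-1$. Let $z=1/\pi$, $\mathsf D_0(x)=-x$ and $\mathsf D_b(x)=\rho_b+x$. Define polynomials
$$g_n(x)=(\mathsf F_Zf)(x/p)\sum_{m_0+\dots+m_r=n}\ \prod_{b=0}^r\theta_{m_b}\,\phi(\mathsf D_b(x);-m_b),$$
where $\mathsf F_Z$ acts on the coefficients of $f$. By Lemma 3.1(2),
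$$\sum_ng_n(0)=\prod_b\gamma_0(\pi\rho_b)\cdot\mathsf F_Z(\alpha|_Z)=(\mathsf F_{X_-}\alpha)|_Z.$$
Put $c_n=(0,g_n-g_n(0))$, except that we add $(\mathsf F_{X_-}\alpha,(\mathsf F_{X_-}\alpha)|_Z)$ to $c_0$. The first components of the $c_n$ then sum to $\mathsf F_{X_-}\alpha$, and the second components sum to $\sum g_n$. Let $v_n=\Theta(c_n)$.

Condition (a) holds because $\Theta$ is graded and $\deg_xg_n\le n+r-1$. Condition (b) follows from (6.2), Lemma 3.1(1) and the identity
$$\phi(\mathsf D+kz;-m)\,\phi(\mathsf D;k)=\phi(\mathsf D;k-m). \tag{6.3}$$

For (c) we compute $\sum_nI_\bullet(c_n)$. Consider first $\bullet=\pm$ and the coefficient of $\mathfrak q^{\pm k}$ with $k>0$. By (6.3) and Lemma 3.1(2), it vanishes unless $k=pk'$. In that case it is $\mathsf F_{X_\pm}$ applied to the coefficient of $\mathfrak q^{\pm k'}$ in $I_\pm(c)$, because
$$\begin{aligned}
\mathsf F_{X_-}\imath_*\beta&=\imath_*\Big[p^{-r}\prod_b\gamma_0(\pi\rho_b)\cdot\mathsf F_Z(1)\,p^{-\deg}\beta\Big],\\
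\mathsf F_{X_+}\jmath_*\beta&=\jmath_*\Big[p^{-1}\gamma_0(-\pi\zeta)\prod_b\gamma_0(\pi(\rho_b+\zeta))\cdot\mathsf F_Z(1)\,p^{-\deg}\beta\Big].
\end{aligned}$$
The factors $p^{-r}$ and $p^{-1}$ cancel the effect of $p^{-\deg}$ on the denominators $\prod\rho_b$ and $-\zeta$.

For $k=0$ the identity for $X_-$ holds by the choice of $c_0$. For $X_+$, the blowup formula [Fu, Theorem 15.4] says that the total Chern class is
$$c(TX_+)=\mathsf k\Big(c(TX_-),\ c(TZ)\prod_{b=0}^r(1+\mathsf D_b(x))\Big).$$
Since $\mathsf k$ is a graded ring homomorphism, the analogous formula holds for every multiplicative class. Applied to $\gamma_0(\pi\,\cdot)$, it gives $\sum_n\mathsf k(c_n)=\mathsf F_{X_+}\mathsf k(c)$.

Finally let $\bullet=j$ and $p\nmid2J$. By (3.2), Lemma 3.2(2) and the relation $\partial\sigma=p\,\sigma\partial$,
$$\sum_nI_j(c_n)=(\mathsf F_Zf)(z\partial/p)\sum_m\theta_m\,\mathcal I_j(\pi\mathsf D(0)-m)=\mathfrak g^{-r}\,\mathsf F_Z\,\sigma I_j(c).$$
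Thus (c) holds in all cases, and Corollary 4.4 completes the proof. $\square$

## 7. Conjecture and discussion

The criterion of Section 4 needs only a formal decomposition, a bound on denominators, and a description of the decomposition along the extremal curve. This suggests the following.

**Conjecture 7.1.** *After a suitable normalization of the summands, Theorem 1.2(1)–(3) holds for the decompositions of Gu–Yu–Yu [GYY] attached to simple discrepant GIT wall-crossings.*

When $p\mid2J$ and $p\nmid e_0$, we have shown that $\mathscr R$ is a Frobenius-stable direct summand on the annulus $1<|\mathfrak q|<R_p^J$. Its splitting into copies of $\mathrm{QDM}(Z)$ has been shown to converge only for large $|\mathfrak q|$. We do not have a formula for Frobenius on $\mathscr R$ at these primes.

## Appendix A. Denominators of Gromov–Witten invariants

**Lemma A.1.** *Let $X\subset\mathbb P^m$ be a smooth projective variety. There is an integer $a$ such that $(ak)!\,\langle\alpha_1,\dots,\alpha_n\rangle_{0,n,d}\in\mathbb Z$ for all $n\ge3$, all integral classes $\alpha_i$, and all curve classes $d$ of degree $k$. In particular, these invariants have $p$-adic absolute value at most $p^{ak}$.*

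*Proof.* We may assume $k>0$ and $m\ge3$. A very general hypersurface of large degree in $\mathbb P^m$ contains no rational curve [Ei]. Let $Y$ be the union of $2m+1$ general translates of one, and let $a=\deg Y$. No point lies on more than $m$ of the translates. So every rational curve meets $Y$ in a finite set with at least three points.

Let $\mathcal P=\overline{\mathcal M}_{0,n}(\mathbb P^m,k)$. In $\overline{\mathcal M}_{0,n+ak}(\mathbb P^m,k)$ consider the maps with smooth domain, transverse to $Y$, whose last $ak$ markings form the preimage of $Y$. Let $\mathcal P'$ be the closure of this locus. The forgetful map $\mathcal P'\to\mathcal P$ has degree $(ak)!$.

We claim that a point $f\colon C\to\mathbb P^m$ of $\mathcal P'$ has no non-trivial automorphism. Each connected component of $f^{-1}(Y)$ is a point or a tree of contracted components. A local equation of $Y$ winds positively along the boundary of a small neighbourhood of it. By the argument principle, nearby maps with smooth domain meet $Y$ in that neighbourhood. So each connected component contains a marking and is preserved by every automorphism.

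A non-contracted irreducible component of $C$ meets at least three of these connected components. Since $C$ is a tree, it meets each in a single point, and no other irreducible component meets all three. An automorphism therefore fixes it pointwise. By stability in genus zero, the automorphism is also trivial on the contracted trees. This proves the claim, so $\mathcal P'$ is a proper algebraic space.

The stack $\overline{\mathcal M}_{0,n}(X,d)$ is closed in the smooth quotient stack $\mathcal P$, and its virtual class lies in the integral equivariant Chow group [EG]. Cap it with $\prod\mathrm{ev}_i^*\alpha_i$ and push forward to $\mathcal P$. Poincaré duality on the Borel construction gives a class $\beta\in H^*(\mathcal P;\mathbb Z)$ whose integral is the invariant. Then $(ak)!\int_{\mathcal P}\beta=\int_{\mathcal P'}\beta$ is an integer. $\square$
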